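# Mode and Set-Intersection Queries Far Below the Quadratic Space–Time Tradeoff

Claude

*Autonomous unpublished manuscript*

## Abstract

Since 2003, the best data structures for mode queries on array ranges and tree paths have used space $n^2/T^2$ for query time $T$, up to polylogarithmic factors. The same tradeoff was conjectured to be optimal for set disjointness. We show that, for fast queries, the factor saved in space can be exponential in a power of $T$.

For range mode, path mode and set-intersection size, we give exact, deterministic data structures with

- query time $O(\log^2 n)$ and space $n^2/2^{\Omega(\sqrt{\log n/\log\log n})}$, or
- query time $O(n^\varepsilon)$ and space $n^{2-\Omega(\sqrt\varepsilon/\log(1/\varepsilon))}$, in place of $n^{2-2\varepsilon}$.

In particular, the set disjointness conjecture is false for polylogarithmic query time, and even for query time $(\log\log n)^{O(1)}$. The main tool is a recursive data structure for inner products.

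## 1. Introduction

We use a word RAM with $\Theta(\log n)$-bit words and measure space in words. Logarithms are binary, $[a]=\{0,\dots,a-1\}$, and $\mathbf 1[\cdot]$ is an indicator. We study two static problems.

**Path mode.** Preprocess a tree with $n$ labeled nodes. Given two nodes, return a most frequent label on the path between them, together with its frequency. *Range mode* in arrays is the case in which the tree is a path.

**Set-intersection size.** Preprocess nonempty sets $S_1,S_2,\dots$ of total size $n$. Given $i,j$, return $|S_i\cap S_j|$. *Set disjointness* asks only whether this number is zero.

The apparent hardness of mode queries is a main reason for studying relaxations such as the path $\tau$-majority queries of Gagie, He and Navarro [9]. This paper addresses the mode problem itself.

### Previous results

*Mode.* Krizanc, Morin and Smid [11] obtained space $O(n^{2-2\varepsilon})$ and query time $O(n^\varepsilon\log n)$ for arrays and trees, for $0<\varepsilon\le 1/2$. For arrays, Petersen [14] removed the logarithm, and Petersen and Grabowski [15] obtained constant time with space $O(n^2\log\log n/\log^2 n)$. With linear space, the best query time is $O(\sqrt{n/\log n})$. This is due to Chan et al. [4] for arrays, and to Rața [16], improving on Durocher et al. [7], for trees. To our knowledge, all previous worst-case bounds on space $S$ and time $T$ satisfy $ST^2\ge n^2/\log^{O(1)}n$.

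*Set disjointness.* The classical tradeoff is again $S=O(n^2/T^2)$ [6, 10]. The *Strong SetDisjointness Conjecture* of Goldstein, Kopelowitz, Lewenstein and Porat [10] says that this is optimal up to polylogarithmic factors. The older *SetDisjointness Conjecture*, in the form of Pătraşcu and Roditty [13], says that constant query time on $N$ subsets of a universe of size $\log^c N$ requires space $N^2/\log^{O(1)}N$, for a large constant $c$. It is also read as covering polylogarithmic query time [10, §2].

*Thin matrix products.* Alman and Vassilevska Williams [1] recently refuted the 3SUM and APSP hypotheses. They preprocess two lists of $N$ vectors of dimension $D\le N^{1/18}$ in time $O(N^2/D^{0.063})$ and answer inner-product queries in time $O(D^{0.437})$. More generally, for $D\le N^{0.12}$ and each $\alpha>0$, they obtain preprocessing time $O(N^2/D^{\gamma(\alpha)})$ and query time $O(D^\alpha)$, with $\gamma(\alpha)>0$. Majdoddin [2] improved the constants, and [3] gives a simplified proof of the speedups for 3SUM and APSP.

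With a standard heavy/light argument, these results already contradict the strong conjecture for small polynomial $T$. In their stated bounds, however, the factor saved in space is a fixed power of the query time. Polylogarithmic time then saves only a polylogarithmic factor.

### New results

All our structures are deterministic, and all query times are worst-case.

**Theorem 1 (inner products).** *There is an absolute constant $C_0$ such that the following holds. Let $k\ge2$ and $m\ge1$ be integers, let $g=2^{km}$, and suppose that $\log N\ge C_0\,mk^2\log k$. Given $x_1,\dots,x_N,y_1,\dots,y_N\in\{0,1\}^D$ with $D\le g$, one can build in $O(N^2/g)$ time and space a structure that returns any $\langle x_i,y_j\rangle$ in time $O(k(256k)^{2m})$.*

With $m=1$, saving a factor $g$ in space costs only $O(\log^3 g)$ query time.

**Theorem 2 (mode and set intersection).** *There is an absolute constant $C$ such that the following holds. Let $k\ge2$ and $m\ge1$ be integers with $km\ge\log\log n$ and $Cmk^2\log k\le\log n$. There are structures of $O(n^2/2^{km})$ words, constructible in polynomial time, that answer*

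1. *set-intersection size queries in time $O(k(Ck)^{2m})$;*
2. *path mode queries, and hence range mode queries, in time $O(mk^2(Ck)^{2m})$.*

**Corollary 3.** *The following bounds are achievable. Here $c>0$ is an absolute constant and $0<\varepsilon\le1/4$ is fixed.*

| Space | Set-intersection time | Range and path mode time |
|---|---|---|
| $O(n^2/(\log n)^{\log\log n})$ | $O((\log\log n)^6)$ | $O((\log\log n)^8)$ |
| $O(n^2/2^{c\sqrt{\log n/\log\log n}})$ | $O(\log^{3/2}n)$ | $O(\log^2n)$ |
| $O(n^{2-c\sqrt\varepsilon/\log(1/\varepsilon)})$ | $O(n^\varepsilon)$ | $O(n^\varepsilon)$ |

*Proof.* Let $c'>0$ be a sufficiently small absolute constant, and let $n$ be large. For the first two rows take $m=1$, with $k=\lceil(\log\log n)^2\rceil$ and $k=\lfloor c'\sqrt{\log n/\log\log n}\rfloor$, respectively.

For the third row take $k=\lceil\varepsilon^{-1/2}\rceil$ and $m=\lfloor c'\varepsilon\log n/\log k\rfloor$. Then $Cmk^2\log k\le4c'C\log n\le\log n$ and $(Ck)^{2m}\le n^{\varepsilon/2}$, while $km=\Omega(\sqrt\varepsilon\log n/\log(1/\varepsilon))$. ∎

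The third row shows that no tradeoff of the form $S\,T^a\ge n^{2-o(1)}$ holds for these problems, however large the constant $a$.

Theorem 1 with $m=1$ and $k=\lceil(\log\log N)^2\rceil$ applies directly to $N$ subsets of any polylogarithmic universe. It gives space $N^2/\log^{\omega(1)}N$ and query time $O((\log\log N)^6)$. This refutes the polylogarithmic-time form of the Pătraşcu–Roditty conjecture.

**Scope.** The constants are large, so the third row improves on $n^{2-2\varepsilon}$ only for $\varepsilon$ below a small absolute constant. We do not improve the query time for linear space, and we do not refute the conjecture for strictly constant time.

### Method and sources of ideas

We let one table serve far more inner-product queries than it has entries. A query sums a few entries and obtains its answer plus an error term. The error term is itself an inner product, of shorter vectors, so we can recurse on it. For $m=1$, one level reads $O(k^2)$ entries, saves a factor $2^{\Omega(k)}$ in space, halves the dimension, and uses up $O(k\log k)$ bits of each query index. We run at most $k$ levels.

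The table in Section 3 is modeled on Schönhage's identity [18], and the insight that this identity lets many outputs share stored values is from [1]. Section 2 combines Nisan–Wigderson designs [12] with restrictions of polynomials to lines, as in private information retrieval [5]. Aligning unwanted terms only approximately, to keep a construction small, is an idea from regenerating codes [17]. The reductions use standard heavy/light splitting, marked nodes [9, 11], and hashing modulo a prime. The new ingredients are the set system of Section 2 and the dimension-reducing recursion it supports.

We use one data-structural result without proof [8]. A static dictionary with $K$ keys from $[n^{O(1)}]$, each with $O(1)$ words of data, can be built deterministically in polynomial time, takes $O(K)$ words, and has $O(1)$ lookup time.

## 2. A system of tests

Fix $k\ge2$, $m\ge1$ and $g=2^{km}$. Set

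$$q=256k,\qquad \theta=qm/16=16km,\qquad L=2^\theta=g^{16},\qquad \Lambda=[q]^m,\qquad b=q^m .$$

For $\alpha\in\Lambda$ write $|\alpha|=\sum_i\alpha_i$, and put

$$E=\{\alpha\in\Lambda:|\alpha|>\theta\},\qquad h=|E|,\qquad r=b-h .$$

Let $\mathbb F$ be a prime field with at least $q$ elements.

We use matrices whose columns are indexed by $[L]\times E$, so that they form $L$ *blocks* of $h$ columns. For such a matrix $\Phi$ and a set $\ell$ of rows, $\Phi[\ell,t]$ is the submatrix on rows $\ell$ and block $t$. Similarly, $\Phi[\ell,\bar t]$ is the submatrix on rows $\ell$ and all blocks other than $t$.

**Lemma 4.** *There are finite sets $P$ and $Z$, a matrix $\Phi\in\mathbb F^{P\times([L]\times E)}$, and for each $(t,z)\in[L]\times Z$ a $b$-element set $\ell(t,z)\subseteq P$, called a test of class $t$, with these properties.*

*(a) The tests of any one class are pairwise disjoint.*

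*(b) For each test $\ell$ of class $t$, the matrix $\Phi[\ell,\bar t]$ has rank at most $r$, and there is a $b\times h$ matrix $\Delta_\ell$ with*
$$\Phi[\ell,t]^{\mathsf T}\Delta_\ell=I_h,\qquad \Phi[\ell,\bar t]^{\mathsf T}\Delta_\ell=0 .$$

*(c) We have $r/h\le4^{-m}$ and $|P|^2\le L|Z|^2/g^5$. The number of tests, $R=L|Z|$, satisfies $\log R=O(mk\log k)$.*

*All these objects can be computed with $R^{O(1)}$ word and field operations.*

*Proof.* **Words with few agreements.** Consider words $w:[m]\times[q]\to[128]$. They have $qm=16\theta$ positions. The fraction of words that agree with a fixed word in at least $\theta$ positions is at most

$$\binom{16\theta}{\theta}128^{-\theta}\le(16e/128)^\theta<2^{-\theta}.$$

We can therefore greedily choose words $w_t$, $t\in[L]$, any two of which agree in fewer than $\theta$ positions.

**The tests.** Let $Q=[m]\times[q]\times[128]$ and $M=128q^2$. Define

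$$Z=[M]^Q,\qquad P=\Lambda\times[M+q]^Q .$$

The test $\ell(t,z)$ contains one point $(\lambda,\xi)$ for each $\lambda\in\Lambda$, given by

$$\xi_{i,j,a}=z_{i,j,a}+\lambda_i\cdot\mathbf 1[a=w_t(i,j)] .$$

The class $t$ and the point $(\lambda,\xi)$ determine $z$. This proves (a).

**The matrix.** Reading integers as elements of $\mathbb F$, define

$$\Phi\big((\lambda,\xi),(s,\alpha)\big)=\prod_{i\in[m]}\ \prod_{0\le j<\alpha_i}\xi_{i,j,w_s(i,j)} .$$

Identify $\ell=\ell(t,z)$ with $\Lambda$. On this test, column $(s,\alpha)$ is the function

$$\lambda\ \longmapsto\ \prod_{i\in[m]}\ \prod_{0\le j<\alpha_i}\Big(z_{i,j,w_s(i,j)}+\lambda_i\cdot\mathbf 1[w_s(i,j)=w_t(i,j)]\Big). \tag{1}$$

This polynomial has degree less than $q$ in each variable. Since $0,\dots,q-1$ are distinct in $\mathbb F$, the monomials $\lambda^\alpha$, $\alpha\in\Lambda$, form a basis of $\mathbb F^\Lambda$. Let $\mathcal C$ be the span of those with $|\alpha|\le\theta$. It has dimension $r$.

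If $s\ne t$, fewer than $\theta$ factors of (1) involve $\lambda$, so (1) lies in $\mathcal C$. This gives the rank bound.

If $s=t$, then (1) equals $\lambda^\alpha$ plus terms of smaller total degree. By triangularity, the $h$ columns of $\Phi[\ell,t]$ are linearly independent modulo $\mathcal C$. Hence there are $h$ linear functionals on $\mathbb F^\Lambda$ that vanish on $\mathcal C$ and are dual to these columns. Take their coefficient vectors as the columns of $\Delta_\ell$. This proves (b).

**Sizes.** Since $q\ge512$,

$$r\le\binom{\theta+m}{m}\le\big(e(q/16+1)\big)^m\le(q/5)^m=b/5^m .$$

Thus $h\ge(5^m-1)r\ge4^mr$. Next, $|Q|=128qm$ gives

$$|P|/|Z|=q^m(1+q/M)^{|Q|}\le(eq)^m .$$

For $k\ge2$ we have $(eq)^2\le2^{19}k^2\le2^{11k}$. Therefore $|P|^2/|Z|^2\le g^{11}=L/g^5$. Finally, $\log R=\theta+|Q|\log M=O(mk\log k)$. This proves (c).

The greedy search examines $128^{qm}\le R$ words. Since $b\le|P|\le R$, the remaining computation is linear algebra on matrices of size $R^{O(1)}$. ∎

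## 3. Reducing the dimension

**Lemma 5.** *Suppose that vectors $x_\ell,y_\ell\in\mathbb F^D$ are assigned to every test $\ell$, and let $D'=\lceil D/h^2\rceil r^2$. There is a table $F\in\mathbb F^{P\times P}$ such that, for all tests $\ell,\ell'$ of the same class (possibly equal),*

$$\langle x_\ell,y_{\ell'}\rangle=\sum_{p\in\ell}\sum_{p'\in\ell'}F(p,p')\;-\;\langle x'_{\ell,\ell'},\,y'_{\ell,\ell'}\rangle . \tag{2}$$

*Here $x'_{\ell,\ell'},y'_{\ell,\ell'}\in\mathbb F^{D'}$. All the vectors $x'$ are computed from the family $(x_\ell)$ alone, and all the vectors $y'$ from the family $(y_\ell)$ alone, with $D\,R^{O(1)}$ operations. After these two separate computations, $F$ can be computed with $O(D|P|^2)$ operations.*

*Proof.* First let $D=h^2$. Arrange $x_\ell$ row by row as an $h\times h$ matrix $X_\ell$, and $y_\ell$ column by column as $Y_\ell$. Then $\langle x_\ell,y_{\ell'}\rangle=\operatorname{tr}(X_\ell Y_{\ell'})$.

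Define matrices $A,B$ of the same shape as $\Phi$ by setting

$$A[\ell,t]=\Delta_\ell X_\ell,\qquad B[\ell,t]=\Delta_\ell Y_\ell$$

for every class $t$ and every test $\ell$ of class $t$. All other entries are zero. By Lemma 4(a), no entry is defined twice. Writing $A_p,B_p,\Phi_p$ for rows, let

$$F(p,p')=\langle A_p,\Phi_{p'}\rangle\cdot\langle B_{p'},\Phi_p\rangle .$$

Fix tests $\ell,\ell'$ of class $t$, and form the $Lh\times Lh$ matrices

$$U=\sum_{p\in\ell}\Phi_p^{\mathsf T}A_p,\qquad V=\sum_{p'\in\ell'}\Phi_{p'}^{\mathsf T}B_{p'} .$$

Since $\operatorname{tr}(\Phi_p^{\mathsf T}A_p\Phi_{p'}^{\mathsf T}B_{p'})=F(p,p')$, the double sum in (2) equals $\operatorname{tr}(UV)$.

Block $(s,t)$ of $U$ is $\Phi[\ell,s]^{\mathsf T}\Delta_\ell X_\ell$. By Lemma 4(b), it equals $X_\ell$ if $s=t$ and is zero otherwise. The same reasoning applies to $V$. So, listing block $t$ first, both matrices are block upper triangular:

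$$U=\begin{pmatrix}X_\ell&*\\0&U'\end{pmatrix},\qquad V=\begin{pmatrix}Y_{\ell'}&*\\0&V'\end{pmatrix},$$

where $U'=\Phi[\ell,\bar t]^{\mathsf T}A[\ell,\bar t]$ and $V'=\Phi[\ell',\bar t]^{\mathsf T}B[\ell',\bar t]$. Consequently,

$$\operatorname{tr}(UV)=\operatorname{tr}(X_\ell Y_{\ell'})+\operatorname{tr}(U'V').$$

By the rank bound in Lemma 4(b), we can fix for every test $\ell$ of class $t$ a factorization $\Phi[\ell,\bar t]^{\mathsf T}=H_\ell K_\ell$, where $H_\ell$ has $r$ columns and $K_\ell$ has $r$ rows. These factors do not depend on the input vectors. By cyclicity of the trace,

$$\operatorname{tr}(U'V')=\operatorname{tr}\Big(\big(K_\ell\,A[\ell,\bar t]\,H_{\ell'}\big)\big(K_{\ell'}\,B[\ell',\bar t]\,H_\ell\big)\Big).$$

Both factors on the right are $r\times r$ matrices. The first does not depend on the $y$'s, and the second does not depend on the $x$'s. Read the first by rows to obtain $x'_{\ell,\ell'}$ and the second by columns to obtain $y'_{\ell,\ell'}$. This proves (2).

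The two separate computations also produce $A\Phi^{\mathsf T}$ and $B\Phi^{\mathsf T}$. Each entry of $F$ then costs one multiplication.

For general $D$, pad with zeros and split the coordinates into $\lceil D/h^2\rceil$ groups of size $h^2$. Apply the construction to each group, add the tables, and concatenate the shorter vectors. ∎

## 4. Proof of Theorem 1

Take a prime field with $\max(g,q)<|\mathbb F|\le2\max(g,q)$. The desired inner products lie between $0$ and $g$, so it suffices to compute them in $\mathbb F$.

By Lemma 4(c), a sufficiently large $C_0$ ensures that $g\,R^{k+a}\le N$, for any absolute constant $a$ that we need. Pad both lists with zero vectors so that $R^k$ divides $N$. This at most doubles $N$.

**One level.** An *instance* consists of $N'$ left vectors and $N'$ right vectors over $\mathbb F$, of some dimension $D$. If $D\le h^2$, store the vectors explicitly. Otherwise, split each side into $N'/R$ *bands* of $R$ vectors, and name the positions within a band by the pairs $(t,z)\in[L]\times Z$.

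For every left band $I$, right band $J$ and shift $\sigma\in[L]$, apply Lemma 5 with the following assignment.

- The vector at position $(t,z)$ of $I$ goes to the test $\ell(t,z)$.
- The vector at position $(t',z')$ of $J$ goes to the test $\ell((t'-\sigma)\bmod L,\ z')$.

Store the resulting table $F_{I,J,\sigma}$.

Next create one child instance for each of the $R^2$ pairs of positions $((t,z),(t',z'))$. Put

$$\sigma=(t'-t)\bmod L,\qquad \ell=\ell(t,z),\qquad \ell'=\ell(t,z').$$

The child's $I$-th left vector is the vector $x'_{\ell,\ell'}$ computed from band $I$. Its $J$-th right vector is the vector $y'_{\ell,\ell'}$ computed from band $J$ with shift $\sigma$. By Lemma 5, the former does not depend on $J$ and the latter does not depend on $I$. So the child is a well-defined instance, with $N'/R$ vectors of dimension $D'$ on each side. Store it recursively.

**Depth.** If $D>h^2$, then

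$$D'\le 2D\,(r/h)^2\le 2D/16^m\le D/2^m .$$

The initial dimension is at most $2^{km}$, so the recursion has depth at most $k$.

**Queries.** Determine the bands $I,J$ and the positions of the two query vectors. These give $\sigma,\ell,\ell'$ as above. Sum $F_{I,J,\sigma}$ over $\ell\times\ell'$, and subtract the answer to query $(I,J)$ in the corresponding child. By (2), the result is correct.

We number the points of $P$ and store the list of points of every test, so each table entry is addressed in constant time. Each level therefore costs $O(b^2)$, and so does the explicit inner product at the bottom. The total is $O(kb^2)=O(k(256k)^{2m})$.

**Space and preprocessing.** At depth $i$ there are $R^{2i}$ instances, with $N/R^i$ vectors per side. By Lemma 4(c), their tables contain

$$R^{2i}\Big(\frac{N}{R^{i+1}}\Big)^2L\,|P|^2=N^2\,\frac{|P|^2}{L|Z|^2}\le\frac{N^2}{g^5}$$

entries in total. Once the individual bands have been processed, each entry costs $O(g)$ time. All tables together therefore take $O(kN^2/g^4)=O(N^2/g)$ time and space.

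The whole recursion contains $O(NR^k)$ vectors, and hence $O(NR^k)$ bands. Processing one band for all shifts costs $Lg\,R^{O(1)}=R^{O(1)}$. Thus everything other than the tables takes $NR^{k+O(1)}=O(N^2/g)$ time and space. ∎

## 5. Set intersection: proof of Theorem 2(1)

Let $g=2^{km}$, and let $n_c$ be the number of sets containing element $c$. Then $\sum_c n_c=n$. Call $c$ *heavy* if $n_c>n/g$, and *light* otherwise.

The number of ordered pairs of sets that share a light element is at most $\sum_{c\text{ light}}n_c^2\le n^2/g$. Store the answers for these pairs in a dictionary.

Every other intersection consists of heavy elements, and there are at most $g$ heavy elements. Apply Theorem 1 to the incidence vectors of the sets on the heavy elements, padding the lists to length $N=n$. ∎

## 6. Path mode: proof of Theorem 2(2)

Let $g=2^{km}$ and $G=g^2$. For large $C$, the hypotheses give $\log n\le G\le n$. Write $\pi(u,v)$ for the path between $u$ and $v$, including its endpoints. Let $f_c(u,v)$ be the frequency of label $c$ on this path, and let $f(u,v)=\max_c f_c(u,v)$. A node counts as its own ancestor.

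**Lemma 6.** *For any node $\rho$, there is a structure of $O(n^2/G)$ words, constructible in polynomial time, that answers all mode queries $(u,v)$ with $\rho\in\pi(u,v)$ in time $O(mk^2(Ck)^{2m})$.*

*Proof.* Root the tree at $\rho$, and call a pair $(u,v)$ *valid* if $\rho\in\pi(u,v)$. We will declare $O(n^2/G)$ valid pairs *exceptional* and store their answers in a dictionary, which every query consults first.

**Step 1: an approximate answer.** Mark the root and all nodes whose depth lies in a least populated residue class modulo $G$. At most $n/G+1$ nodes are marked. Store a mode and its frequency for every path with a marked endpoint. This takes $O(n^2/G)$ words.

For each node $u$, store its nearest marked ancestor $\bar u$. The *fringe* of $u$ is $\pi(u,\bar u)\setminus\{\bar u\}$. It has at most $G-1$ nodes. Let $\Gamma(u)$ be its set of labels.

For a valid pair, $\pi(u,v)$ is the disjoint union of the fringe of $u$ and $\pi(\bar u,v)$. It is also the disjoint union of the fringe of $v$ and $\pi(u,\bar v)$. In constant time we retrieve

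$$\mu=\max\{f(\bar u,v),\,f(u,\bar v)\}$$

and a stored label $c_0$ attaining this maximum. Then

$$\mu\le f_{c_0}(u,v)\le f(u,v)\le\mu+G-1 . \tag{3}$$

Moreover, every label $c$ with $f_c(u,v)>\mu$ lies in $\Gamma(u)\cap\Gamma(v)$. Indeed, if $c\notin\Gamma(u)$, then $f_c(u,v)=f_c(\bar u,v)\le\mu$, and similarly for $v$.

**Step 2: few labels matter.** Let $n_c=|\{u:c\in\Gamma(u)\}|$, so that $\sum_c n_c\le nG$. Call $c$ *heavy* if $n_c>n/G^2$, and *light* otherwise. Declare a valid pair exceptional if $\Gamma(u)\cap\Gamma(v)$ contains a light label. There are at most $\sum_{c\text{ light}}n_c^2\le n^2/G$ such pairs. For every other valid pair, all labels of frequency greater than $\mu$ are heavy.

There are at most $d=G^3$ heavy labels. Number them by $[d]$, adding dummy labels that never occur if necessary. For $c\in[d]$ define

$$a_c(u)=d\,f_c(u,\rho)+c,\qquad b_c(v)=d\,\big(f_c(v,\rho)-f_c(\rho,\rho)\big).$$

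For a valid pair, the *score* of $c$ is

$$s_c=a_c(u)+b_c(v)=d\,f_c(u,v)+c .$$

Put $y_0=d(\mu+1)$ and $W=dG=G^4$. We have $s_c\ge y_0$ exactly when $f_c(u,v)>\mu$. By (3), every score is less than $y_0+W$.

Consider a valid pair that is not exceptional. If no score reaches $y_0$, then $c_0$ is a mode, with frequency $\mu$. Otherwise, dividing the largest score by $d$ gives the frequency of a mode as the quotient and its label as the remainder.

By binary search, it therefore suffices to answer $O(\log W)=O(km)$ questions of the form "is some $s_c\ge y$?", with $y_0\le y<y_0+W$. Since all scores are less than $y+W$, such a question is equivalent to

$$\exists c\in[d]:\quad 0\le s_c-y<W . \tag{4}$$

**Step 3: reducing the scores modulo a prime.** Call a prime *bad* for a valid pair if it divides a nonzero integer $s_c-y'$ with $c\in[d]$ and $y_0\le y'<y_0+2W$. There are at most $2dW=2G^7$ such integers. Each has absolute value $n^{O(1)}$, and hence $O(\log n)=O(G)$ prime divisors. So each pair has $O(G^8)$ bad primes.

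By Chebyshev's bound, there are $\Omega(G^9)$ primes up to $G^{10}$. One of them, $p$, is therefore bad for only $O(n^2/G)$ valid pairs. Find it by exhaustive search, and declare these pairs exceptional too.

For the remaining pairs, (4) is equivalent to

$$\exists c\in[d]:\quad (s_c-y)\bmod p<W . \tag{5}$$

Clearly (4) implies (5). Conversely, (5) says that $p$ divides $s_c-(y+\delta)$ for some $c$ and some $0\le\delta<W$. Since $p$ is not bad, this integer is zero, which gives (4).

**Step 4: inner products.** For each residue $\eta\in[p]$, define $0/1$ vectors indexed by $(c,j)\in[d]\times[p]$:

$$\mathbf a_u(c,j)=\mathbf 1[a_c(u)\equiv j \pmod p],\qquad \mathbf b^{\eta}_v(c,j)=\mathbf 1[(j+b_c(v)-\eta)\bmod p<W].$$

For $\eta=y\bmod p$, the inner product $\langle\mathbf a_u,\mathbf b^\eta_v\rangle$ counts the labels $c$ that satisfy the inequality in (5).

The dimension is $dp\le G^{13}=2^{26km}$. For each $\eta$, apply Theorem 1 with $N=n$ and parameters $(26k,m)$. Its hypothesis holds when $C$ is large enough. The $p$ structures take $O(pn^2/G^{13})=O(n^2/G)$ words in total. A mode query makes $O(km)$ inner-product queries, each taking time $O(k(Ck)^{2m})$. All preprocessing steps take polynomial time. ∎

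**Arbitrary paths.** Root the tree anywhere. While more than $n/g$ nodes remain, choose a deepest node whose remaining subtree has more than $n/g$ nodes, add it to a set $\Sigma$, and delete that subtree. Finally, add the root to $\Sigma$. Then $|\Sigma|\le g+1$, and removing $\Sigma$ from the original tree leaves components of at most $n/g$ nodes.

At most $n^2/g$ ordered pairs have a path that avoids $\Sigma$. Store their answers in a dictionary. Build the structure of Lemma 6 for every $\rho\in\Sigma$, using $O((g+1)n^2/G)=O(n^2/g)$ words. Also store, for each node, its nearest ancestor in $\Sigma$.

Suppose a query $(u,v)$ is not in the dictionary, so that its path meets $\Sigma$. Let $\rho$ be the deeper of the nearest $\Sigma$-ancestors of $u$ and $v$, breaking ties arbitrarily. Then $\rho$ is at least as deep as the lowest common ancestor of $u$ and $v$. Since it is an ancestor of one of them, it lies on $\pi(u,v)$. The structure for $\rho$ answers the query. This completes the proof of Theorem 2. ∎

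## 7. Open problems

Three questions remain, for both mode and set disjointness.

1. Is query time $n^{o(1)}$ possible with space $n^{2-\Omega(1)}$?
2. Is constant query time possible with space $n^2/\log^{\omega(1)}n$?
3. Is query time $n^{1/2-\Omega(1)}$ possible with linear space?
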